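# Planarizing Graphs by Vertex Splitting within a Constant Factor of the Optimum

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vertex split replaces a vertex by two copies and divides its edges between them. The splitting number $\operatorname{sn}(G)$ is the least number of splits that makes $G$ planar. Computing it is Max SNP-hard, and recent algorithms solve it exactly when it is small. We give a deterministic polynomial-time algorithm that planarizes every graph $G$ with $O(\operatorname{sn}(G))$ splits, with no restriction on the degrees. This determines the approximability of the problem up to the value of the constant. The algorithm alternates between two steps. The first turns a solution with $K$ splits into a surface embedding of Euler genus $\varepsilon K+O_\varepsilon(\operatorname{sn}(G))$. The second turns an embedding of Euler genus $g$ into a solution with $O(\operatorname{sn}(G)+g)$ splits.

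## 1 Introduction

Crossings make drawings of graphs hard to read, but most graphs that arise in applications cannot be drawn without them. Deleting vertices or edges removes crossings at the price of losing data. *Vertex splitting* keeps every edge and instead shows some vertices in several places. It is used in graph layout [5] and in the visualization of social networks [12]. Since each additional copy burdens the reader, one wants to reach a planar graph with as few splits as possible. The minimum is the *splitting number* $\operatorname{sn}(G)$.

Faria, de Figueiredo, and de Mendonça proved that computing the splitting number is NP-hard [8] and Max SNP-hard [9], even for cubic graphs. Nöllenburg et al. [22] showed that the graphs with splitting number at most $k$ form a minor-closed class. From this they derived a non-uniform FPT algorithm, and they also introduced a version of the problem for drawings. Colin de Verdière and Hliněný [4] later gave a uniform algorithm with running time $2^{\operatorname{poly}(k)}n^2$. These algorithms help only when few splits are needed. Eppstein et al. [6] approximate the *planar split thickness* within a constant factor, but that parameter counts copies per vertex and not their total number.

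We ask how well the splitting number can be approximated in polynomial time. To our knowledge, no constant factor has been published even for cubic graphs. For bounded degree, the splitting number is within a constant factor of the optimum of VERTEX PLANARIZATION, which asks for the fewest vertex deletions that make a graph planar. After work of Chekuri and Sidiropoulos [3], Kawarabayashi and Sidiropoulos [16] approximated that problem within $\Delta^{O(1)}\log^{3.5}n$ for maximum degree $\Delta$. For general graphs they obtained a factor $O(n^\varepsilon)$ in polynomial time and a polylogarithmic factor in quasi-polynomial time [15]. Jansen and Włodarczyk [14] replaced $n$ by the optimum in both factors. For unbounded degree these results do not transfer to splitting: $K_{3,n}$ needs one deletion but $\Omega(n)$ splits.

**Contributions.** Our main result is the following.

**Theorem 1.** *There is a deterministic polynomial-time algorithm that makes any given graph $G$ planar with $O(\operatorname{sn}(G))$ vertex splits.*

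By [9], there is no polynomial-time approximation scheme unless P = NP.

In Section 3 we show how to split a graph for which an embedding of Euler genus $g$ is given. The number of splits is linear in $g$ plus the optimum of VERTEX PLANARIZATION. We round a linear program that has short-cycle constraints, and we compare the result with an optimal integral solution. The rounding uses metric labeling to find a near-optimal low-diameter decomposition, as in the work of Krauthgamer and Roughgarden [19]. Reaching planarity by way of a surface embedding goes back to [3], and the closely related shortest cut graph problem was approximated within $O(\log^2 g)$ by Erickson and Har-Peled [7].

In Section 4 we use a poor solution to find an embedding of much smaller genus. We contract the parts of the solution that are far from all copies, solve the contracted instance approximately, and undo the contractions. Improving a solution by breaking it into small pieces is an idea of Gupta et al. [11], who used it for deletion to bounded treewidth. The contractions are in the spirit of the irrelevant vertex technique [13,20]. Here, however, we keep only a constant number of layers around the copies. The contracted parts are therefore not irrelevant, and we must bound the genus that restoring them adds.

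Section 5 combines the two steps. Two proofs that adapt standard decomposition arguments are in the appendix.

## 2 Preliminaries

Graphs are finite and loopless, and may have parallel edges. A *splitting* of $G$ is a graph $H$ with the same edge set, together with a surjection $\pi\colon V(H)\to V(G)$ that maps the ends of each edge in $H$ to its ends in $G$. The vertices in $\pi^{-1}(v)$ are the *copies* of $v$. We call $v$ *split* if it has several copies, and otherwise we identify it with its copy. The *cost* of $H$ is $|V(H)|-|V(G)|$, which is the number of splits needed to produce $H$. A splitting of cost $s$ has at most $s$ split vertices, and they have at most $2s$ copies in total.

**Problem 1 (MINIMUM SPLITTING NUMBER).** Given a graph $G$, find a planar splitting of $G$ of minimum cost.

The optimum is $\operatorname{sn}(G)$. It does not increase when taking minors [22, Theorem 1] or subdividing edges.

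Let $\operatorname{vp}(G)$ be the least number of vertices whose deletion makes $G$ planar, and let $\operatorname{eg}(G)$ be the Euler genus of $G$. Surfaces may be disconnected, in which case we add up the Euler genera of their components. Two vertices of an embedded graph can be identified after attaching one tube, which raises the Euler genus by at most 2. Hence
$$\operatorname{vp}(G)\le\operatorname{sn}(G)\qquad\text{and}\qquad \operatorname{eg}(G)\le 2\operatorname{sn}(G).\tag{1}$$

**Lemma 1.** *Let $\operatorname{sn}(J)\le k$ and $U\subseteq V(J)$, and consider disjoint connected subgraphs of $J-U$.*

1. *Those with at least three neighbors in $U$ have at most $6(|U|+k)$ such neighbors in total, counted with multiplicity. In particular, there are at most $2(|U|+k)$ of them.*
2. *Those with exactly two neighbors in $U$ determine at most $3(|U|+k)$ distinct pairs.*

*Proof.* For (1), contract the $m$ subgraphs in question. This gives a simple bipartite minor with $m+|U|$ vertices and $e\ge3m$ edges. Euler's formula for a planar splitting of this minor gives $e\le2(m+|U|+k)$, so $e\le 6(|U|+k)$. For (2), the pairs are the edges of a simple minor with vertex set $U$, and Euler's formula applies again. ∎

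We store embeddings as signed rotation systems, so each component is cellularly embedded in its own surface. Passing to this form does not increase the Euler genus; see [21] for background.

A *corner* at a vertex $v$ is the angle between two consecutive edges at $v$. The *radial graph* has a node for every vertex and every face, and one edge for every corner. Its faces correspond to the edges of the embedded graph. Its dual is the 4-regular *medial graph*, whose vertices are the edges of the embedded graph and which also has one edge for every corner. We identify a corner with its edge in either graph.

Homology and intersection numbers are taken modulo 2. The intersection number is bilinear, and a connected compact surface is a sphere with holes exactly when all intersection numbers on it vanish.

We use the following known results.

- **(F1)** In a simple 3-connected plane graph, every face is bounded by an induced cycle whose deletion leaves a connected graph [24].
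- **(F2)** If a connected planar graph is cellularly embedded in a surface other than the sphere, then some non-contractible simple closed curve meets it in at most two points, all of them vertices [23].
- **(F3)** Given a planar graph with edge lengths $x_e\ge0$ and a number $\rho>0$, the vertices can be partitioned so that any two vertices of a class have distance at most $\rho$ in the graph, and only $O(\sum_e x_e/\rho)$ edges join different classes [17].
- **(F4)** Suppose each vertex of a graph has a nonempty list of allowed labels. A labeling that minimizes, within a factor 2, the number of edges whose ends have different labels can be computed in deterministic polynomial time. This is a case of uniform metric labeling [2,18].
- **(F5)** For all sufficiently large $r$, the edges of a simple planar graph with $n$ vertices can be partitioned into *regions* with at most $r$ vertices each, such that the regions contain $O(n/\sqrt r)$ boundary vertices in total, counted with multiplicity. A *boundary vertex* is one that lies in several regions [10].

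## 3 Splitting a Graph with a Given Embedding

**Theorem 2.** *Given a graph $G$ embedded in a surface $\Sigma$ of Euler genus $g$, we can compute a planar splitting of $G$ of cost $O(\operatorname{vp}(G)+g)$ in polynomial time.*

We may assume that $G$ has no isolated vertices. Let $M$ be its medial graph. A set $Y$ of corners is *planarizing* if any two cycles of $M-Y$, not necessarily distinct, have intersection number 0.

**Lemma 2.** *If $Y$ is planarizing, then $M-Y$ is planar, and we can compute a planar splitting of $G$ of cost at most $|Y|$.*

*Proof.* Cut $\Sigma$ along the radial edges in $Y$. The resulting surface consists of the faces of the radial graph, glued along the corners outside $Y$. It contains $M-Y$, and each of its closed curves is homotopic to a closed walk in $M-Y$. Thus its components are spheres with holes. It also contains a splitting of $G$ in which a vertex with $j\ge1$ corners in $Y$ has $j$ copies and all other vertices are unsplit. ∎

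### 3.1 A Small Planarizing Set Exists

**Lemma 3.** *There is a planarizing set $Y^*$ with $|Y^*|\le2\operatorname{vp}(G)+10g$.*

*Proof.* Start with a set $X$ of $\operatorname{vp}(G)$ vertices such that $G-X$ is planar. Let $g_1,g_2,\dots$ be the Euler genera of the induced embeddings of the components of $G-X$, and let
$$\Phi=\sum_{i:\,g_i>0}(2g_i-1).$$
Disjoint subgraphs of a surface have induced Euler genera summing to at most that of the surface, so $\Phi\le2g$.

If some $g_i$ is positive, apply (F2) to that component and add the at most two vertices on the curve to $X$. Cutting along the curve and capping the holes gives either one surface of Euler genus less than $g_i$, or two surfaces whose Euler genera are positive and sum to $g_i$. In both cases $\Phi$ decreases. We thus reach $\Phi=0$ with $|X|\le\operatorname{vp}(G)+4g$.

Let $Y_0$ be the set of all corners at vertices of $X$. Each cycle of $M-Y_0$ is homotopic to a closed walk of $G-X$, so $Y_0$ is planarizing. Choose an inclusion-minimal planarizing set $Y^*\subseteq Y_0$, and view it as a subgraph of the radial graph.

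First, $Y^*$ has cycle rank at most $g$. Indeed, no edge of $Y^*$ joins two components of $M-Y^*$, since restoring such an edge creates no cycle. Hence $Y^*$ contains no nonempty edge cut of $M$. A null-homologous even subgraph of the radial graph bounds a union of radial faces, so it is dual to an edge cut of $M$. Therefore the cycle space of $Y^*$ injects into $H_1(\Sigma)$, which has dimension $g$.

Second, $Y^*$ has no node of degree one. Suppose that $y$ were the only edge of $Y^*$ at some node. The face of $M$ around this node is bounded by $y$ and edges of $M-Y^*$. Thus every cycle created by restoring $y$ is homologous to a sum of cycles of $M-Y^*$, which contradicts minimality.

It follows that the numbers $\deg_{Y^*}(u)-2$, over the nodes $u$ of $Y^*$, are nonnegative and sum to at most $2g$. Each edge of $Y^*$ has exactly one end in $X$. Hence $|Y^*|\le2|X|+2g$. ∎

### 3.2 Finding a Small Planarizing Set

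*Proof of Theorem 2.* Consider the linear program that minimizes $\sum_{e\in E(M)}x_e$ subject to $x\ge0$ and
$$x(C)+x(C')\ge1\quad\text{for all cycles }C,C'\text{ of }M\text{ with intersection number }1.\tag{2}$$
Here $C=C'$ is allowed. The indicator vector of $Y^*$ is feasible.

The constraints can be separated in polynomial time. Suppose that $C,C'$ violate (2), and take a shortest-path tree rooted at a vertex of $C$. Then $C$ is the sum of the fundamental cycles of its non-tree edges, and each of these has length at most $x(C)$. One of them has intersection number 1 with $C'$ and can replace $C$. We replace $C'$ in the same way. So it suffices to fix one shortest-path tree per root and test all pairs of fundamental cycles. We can therefore compute an optimal solution $x$, and $\sum_e x_e\le|Y^*|$.

Use the vertices of $M$ as labels. Allow label $c$ at a vertex $u$ if their distance in $M$ under $x$ is at most $1/8$.

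There is a labeling in which only $O(|Y^*|)$ edges have differently labeled ends. To see this, apply (F3) with $\rho=1/8$ to the planar graph $M-Y^*$, and label each class by one of its vertices. The edges with differently labeled ends are among $Y^*$ and $O(\sum_e x_e)$ further edges. By (F4), we can compute a labeling with $O(|Y^*|)$ such edges without knowing $Y^*$.

Let $Y$ consist of these edges and of the at most $8|Y^*|$ edges with $x_e>1/8$. All vertices of a component of $M-Y$ have the same label $c$. Every cycle in this component is a sum of fundamental cycles of a shortest-path tree rooted at $c$, and each of those has length at most $3/8$. By (2), any two cycles of length at most $3/8$ have intersection number 0. By bilinearity, $Y$ is planarizing. Lemmas 2 and 3 complete the proof. ∎

## 4 From a Splitting to an Embedding of Small Genus

We first remove planar parts that are attached by at most two vertices.

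**Reduction Rule 1.** Let $Q$ be a connected vertex set with $|N(Q)|\le2$. Suppose that $G[Q\cup N(Q)]$ is planar, and that it remains so when the two vertices of $N(Q)$, if there are two, are joined by an edge. Then delete $Q$ and, if $|N(Q)|=2$, add this edge. Also delete any edge that is parallel to another edge.

The rule produces a minor of $G$. Conversely, every planar splitting of the new graph yields one of $G$ with the same cost. We draw the deleted part along the corresponding edge, at a copy of its only neighbor, or separately. So the rule preserves the optimum and allows us to lift solutions. We call $G$ *reduced* if the rule does not apply.

**Theorem 3.** *For every fixed $\varepsilon>0$ there are a constant $c_\varepsilon$ and a polynomial-time algorithm that, given a reduced graph $G$ and a planar splitting of $G$ of cost $K$, computes an embedding of $G$ of Euler genus at most $\varepsilon K+c_\varepsilon\operatorname{sn}(G)$.*

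Throughout this section, $k=\operatorname{sn}(G)$ and $K\ge1$. The algorithm does not need to know $k$.

### 4.1 Contracting the Far Vertices

**Preparation.** We begin by splitting further, along separators of size at most two.

**Lemma 4.** *In polynomial time we can compute a planar splitting $H_0$ of $G$ and a set of $O(K)$ vertices of $H_0$, called terminals, with the following properties.*

1. *All copies of split vertices are terminals.*
2. *$H_0$ is a disjoint union of $O(K)$ graphs, called pieces.*
3. *Each piece either has at most four terminals, or can be completed to a simple 3-connected planar graph by adding edges between its terminals.*

The proof is in Appendix A. A piece with more than four terminals is *large*. We always consider a large piece $R$ together with its added edges, which we call *auxiliary*, and with a fixed plane embedding.

For vertices $u,v$ of $R$, let $d(u,v)$ be half their distance in the radial graph. Thus vertices on a common face, and in particular adjacent vertices, satisfy $d(u,v)\le1$. The *level* of a vertex is its $d$-distance to the terminals of $R$. A vertex is *far* if its level is at least 16.

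Far vertices are not terminals, so they are vertices of $G$. Let $G_1$ arise from $G$ by contracting each component of the subgraph induced by the far vertices. We delete loops and keep parallel edges. Then $\operatorname{sn}(G_1)\le k$. The same contractions in $H_0$ give a planar splitting $H_1$ of $G_1$.

The next lemma is an edge version of the protrusion decompositions of Bodlaender et al. [1]. It is also proved in Appendix A.

**Lemma 5.** *Let $J$ be a connected plane graph with at least one edge. Let $T\subseteq V(J)$ be such that every node of the radial graph is within distance $h$ of $T$. In polynomial time we can partition $E(J)$ into at most $30|T|$ parts, so that each part is incident with at most $4(h+1)$ vertices that lie in $T$ or are incident with another part.*

After the contractions, each large piece satisfies the hypothesis with $h=33$ and with its terminals as $T$. Indeed, contracting edges and deleting loops do not increase radial distances, and each contracted vertex has a neighbor of level at most 15.

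We apply Lemma 5 to these pieces and discard the auxiliary edges. Every other piece becomes a single part. Let $Z$ consist of the terminals and of the vertices incident with several parts. With $b=136$, we obtain the following property.

> $(\ast)$ The edges of $H_1$ are partitioned into $O(K)$ parts. The set $Z$ has size $O(K)$ and contains all copies of split vertices and all vertices incident with several parts. Each part is incident with at most $b$ vertices of $Z$.

### 4.2 Splitting the Contracted Graph

We now show that $(\ast)$ lets us find a much cheaper planar splitting of $G_1$. We need two tools.

**Lemma 6.** *For every fixed $\delta\in(0,1]$ there are an integer $r$ and a polynomial-time algorithm that, given a simple graph $J$ with $n$ vertices and $\operatorname{sn}(J)\le k$, finds a set $S_0$ of at most $\delta n+7k/\delta$ vertices such that every component of $J-S_0$ has at most $r$ vertices.*

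*Proof.* Choose $r$ so large that the total in (F5) is at most $\delta/4$ times the number of vertices. Search the current graph by brute force for a nonempty set $U$ with $|U|\le r$ and $|N(U)|\le\delta|U|$. If there is one, add $N(U)$ to $S_0$, delete $U\cup N(U)$, and repeat. When there is none, add the remaining $n'$ vertices to $S_0$. It suffices to show that $n'\le7k/\delta$.

The remaining graph has no isolated vertices. Apply (F5) to an optimal planar splitting of it, which has at most $n'+k$ vertices. In region $i$, let $A_i$ consist of the boundary vertices and the copies of split vertices, and let $U_i$ consist of the other vertices. Then $N(U_i)\subseteq\pi(A_i)$. Since the search failed, $|A_i|\ge\delta|U_i|$ for all $i$. Summing over the regions gives
$$\frac{\delta(n'+k)}4+2k\ \ge\ \delta\Bigl(n'-k-\frac{n'+k}4\Bigr).$$
Hence $n'\le3k+4k/\delta\le7k/\delta$. ∎

Let $S$ be an independent set of a graph $J$. An *$S$-bridge* consists of a component $Q$ of $J-S$, its neighbors $N(Q)$, and all edges incident with $Q$. We call $Q$ its *interior* and the vertices of $N(Q)$ its *attachments*.

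**Lemma 7.** *Let $\operatorname{sn}(J)\le k$, and let $S$ be an independent set of $J$. Given a planar splitting of cost at most $t$ for every $S$-bridge, we can compute a planar splitting of $J$ of cost $O(|S|+k)+11kt$ in polynomial time.*

*Proof.* Call a bridge *light* if it has at most two attachments, is planar, and remains planar when its two attachments, if there are two, are joined by an edge. Light bridges with the same attachments form one *group*, and their union is planar. Every other bridge is a group by itself.

We output the disjoint union of the groups and the isolated vertices of $S$, with each non-planar bridge replaced by its given splitting. The cost is at most the total number of attachments of all groups, plus $t$ for each non-planar bridge.

For the analysis, fix an optimal planar splitting $J^*$ of $J$. Let $D$ be its set of copies of split vertices, so $|D|\le2k$. Call a bridge *intact* if no vertex of its interior is split in $J^*$. At most $k$ bridges are not intact.

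*There are at most $11k$ non-planar bridges.* If an intact bridge is non-planar, then its interior is adjacent in $J^*$ to two copies of the same vertex. By Lemma 1 applied to $J^*$, at most $4k$ intact interiors have three or more neighbors in $D$. Those with exactly two neighbors in $D$ determine at most $6k$ pairs.

Suppose two intact interiors have the same pair, and this pair consists of copies of one vertex. Contracting a path through either interior identifies the two copies, and so shows that the other bridge is planar. Thus each pair accounts for at most one non-planar bridge. The total is at most $k+4k+6k$.

*The groups have $O(|S|+k)$ attachments in total.* For the light groups and for the bridges with at least three attachments, this follows from Lemma 1 applied to $J$. The non-planar bridges and the bridges that are not intact number $O(k)$.

It remains to count the intact bridges that have two attachments and are not light. Let $S^*$ be the set of copies of vertices of $S$ in $J^*$, so $|S^*|\le|S|+k$. At most $2|S^*|$ of these bridges have an interior with three or more neighbors in $S^*$. Each of the others has exactly two neighbors in $S^*$. No second intact interior has the same two neighbors, since a path through it would show that the bridge is light. So there are at most $3|S^*|$ others. ∎

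**Lemma 8.** *For every fixed $\delta\in(0,1]$ we can compute in polynomial time a planar splitting of $G_1$ of cost $O(\delta K)+c'_\delta k$. The constant $c'_\delta$ depends only on $\delta$, and the constant in $O(\cdot)$ is absolute.*

*Proof.* Subdivide every edge of $G_1$ and $H_1$ once, keeping both halves in the same part. Property $(\ast)$ still holds, and $\pi(Z)$ is now independent. The new vertices will not be split below.

The components of $G_1-\pi(Z)$ are exactly those of $H_1-Z$. Call them *cells*. The *type* of a cell is its neighborhood in $H_1$. All edges incident with a cell lie in one part. So every type has size at most $b$, and there are $2^b\cdot O(K)=O(K)$ types.

Form a simple bipartite graph $J$ on $\pi(Z)$ and the types, in which a type $W$ is adjacent to the vertices of $\pi(W)$. Contracting one cell of each type shows that $J$ is a minor of $G_1$. Apply Lemma 6 to $J$ to obtain $S_0$ and $r$. Let $S$ consist of $S_0\cap\pi(Z)$ and of the sets $\pi(W)$ for all types $W\in S_0$. Then
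$$|S|\le b\,|S_0|=O(\delta K+k/\delta).$$

Consider an $S$-bridge of $G_1$. If its interior contains a cell whose type lies in $S_0$, then the interior is just this cell. Otherwise, the types of all its cells lie in one component of $J-S_0$. In both cases, the edges of the bridge are incident in $H_1$ with at most $br$ vertices of $Z$. Restricting $H_1$ to these edges thus gives a planar splitting of the bridge of cost at most $br$. Apply Lemma 7 with $t=br$, and undo the subdivisions. ∎

### 4.3 Undoing the Contractions

A splitting of $G_1$ need not give a cheap splitting of $G$. It may split a contracted vertex that stands for a wide grid, or arrange its edges in the wrong order. We show that it nevertheless gives an embedding of small genus.

**Lemma 9.** *Given a planar splitting $H_2$ of $G_1$ of cost $s$, we can compute an embedding of $G$ of Euler genus $O(s)$ in polynomial time.*

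Embed each component of $H_2$ on its own sphere. We will use this embedding near the terminals and the embeddings of the large pieces elsewhere. We first find out where the two agree.

Fix a large piece $R$. Let $D_R$ be the set of vertices of $R$ that are neither terminals nor far and that are split in $H_2$. These sets are disjoint for different pieces, so $\sum_R|D_R|\le s$. A vertex of $R$ is *dirty* if it is a terminal, is far, or lies in $D_R$. It is *good* if its $d$-distance to every dirty vertex is at least 3, and *bad* otherwise.

**Lemma 10.** *The boundary of every face of $R$ that is incident with a good vertex also bounds a face of $H_2$.*

*Proof.* Let $C$ be the boundary cycle of such a face. Let $W$ be the set of vertices that share a face with a vertex of $C$. No vertex of $W$ is dirty. Hence the vertices of $W$ have the same incident edges in $H_2$ as in $R$, and they induce the same subgraph.

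By (F1), $C$ is induced and $R-V(C)$ is connected. So the face of $R-V(C)$ that contains $C$ has a connected boundary. This boundary contains all neighbors of $C$, and its vertices lie in $W$. Therefore all edges leaving $C$ in $H_2$ lead to one component of $H_2-V(C)$. They all lie on one side of $C$, and the other side is a face. ∎

Call an edge of $R$ a *source* if it is incident with a terminal, and a *sink* if it is incident with a far vertex. Let $M_R$ be the subgraph of the medial graph of $R$ that keeps all vertices but only the corners at bad vertices.

**Lemma 11.** *In polynomial time we can find a set $\Xi_R$ of at most $200|D_R|$ corners such that $M_R-\Xi_R$ has no path from a source to a sink.*

*Proof.* Suppose that $M_R$ contains $t$ vertex-disjoint source–sink paths. We show that $t\le50|D_R|$. By Menger's theorem, we can then compute a set of at most $50|D_R|$ medial vertices that meets all source–sink paths, and we let $\Xi_R$ consist of the corners incident with them.

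Draw the medial graph as the dual of the radial graph, so that the $t$ paths are disjoint curves. Along a path, the vertices of consecutive corners are equal or adjacent in $R$. The first has level at most 1 and the last has level at least 15. So each path has corners at bad vertices of levels 3, 8, and 13.

These three vertices have $d$-distance at least 3 from all terminals and far vertices. Since they are bad, each has $d$-distance at most 2 from $D_R$. In particular, $t=0$ if $D_R$ is empty.

Otherwise, fix a shortest-path forest of the radial graph rooted at $D_R$. For each of the three corners, define a *route* as follows. It starts where the path crosses the radial edge of the corner, follows this edge to the bad vertex, and then follows at most four forest edges to $D_R$. The three routes of a path end at distinct vertices, because the levels of their ends lie in $[1,5]$, $[6,10]$, and $[11,15]$.

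Each radial edge is crossed by at most one path. So the routes of a path meet at most 12 other paths. The underlying graph of a digraph with outdegree at most 12 is 25-colorable. Hence we can select $t/25$ or more paths such that no route of a selected path meets another selected path.

Shorten each of their routes to start at its last point on its own path. For each vertex of $D_R$, the routes ending there form, without their starting points, a connected set or the empty set. These sets are disjoint from one another and from the selected paths. Contracting the sets and the paths gives a planar bipartite graph in which each selected path has three neighbors in $D_R$. Lemma 1 yields $t/25\le2|D_R|$. ∎

*Proof of Lemma 9.* Let $\Xi=\bigcup_R\Xi_R$, so $|\Xi|\le200s$. In each large piece $R$, color an edge *red* if it is reachable from a source in $M_R-\Xi_R$, and *blue* otherwise. All edges of the other pieces are red. This coloring has three properties:

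- Edges at terminals, including all auxiliary edges, are red.
- Edges at far vertices are blue.
- Every corner at a bad vertex between a red edge and a blue edge lies in $\Xi$.

**Drawing the interface.** Every red edge of a large piece has a bad end. If its other end $v$ is good, subdivide the edge by a new vertex, called a *port*, and recolor the segment from the port to $v$ blue. Afterwards, good vertices are incident only with blue edges. So, apart from the ports, at most $|\Xi|$ vertices are incident with both colors.

Each port lies on two faces of its piece, and by Lemma 10 both are also faces of $H_2$. In every face that has a port, consider the maximal red subpaths of the boundary. Each end of such a subpath is either a port or a bad vertex at which the boundary passes through a corner in $\Xi$. If both ends are ports, join them by a new edge, called a *chord*, drawn inside the face along the subpath. The chords do not cross, and we draw them both in the large pieces and in $H_2$.

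Each port has at most one chord in each of its two faces. So the ports and chords form disjoint paths and cycles, which we call *seams*. A path seam may be a single port. Each missing chord at a port can be charged to the corner in $\Xi$ at the other end of the red subpath, and no corner is charged twice. Hence there are at most $|\Xi|/2$ path seams.

A chord and its red subpath bound a disk, and the two chords at a port separate its red edge from its blue edge. Therefore, in both drawings, the red edges leave a seam on one side and the blue edges leave it on the other side.

**Gluing.** Define two plane graphs.

- $A$ is the subgraph of the modified $H_2$ formed by the red edges and the seams. It contains no auxiliary edges and no copies of contracted vertices.
- $B$ is the subgraph of the modified large pieces formed by the blue edges and the seams. It contains no terminals.

Put each component of $A$ and of $B$ on its own sphere, with the inherited embedding.

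In each of $A$ and $B$, every seam has a side on which no edge is attached. On this side we choose a closed disk that meets the graph exactly in the seam and has the seam on its boundary. For a cycle seam this is a face, and for a path seam it is a thin disk along the path. The disks can be chosen pairwise disjoint. For each seam, remove the interiors of its two disks and glue the two boundary circles so that the two versions of the seam coincide.

Let $\Lambda$ be the multigraph whose nodes are the components of $A$ and $B$, and in which each seam is an edge joining the two components that contain it. The glued surface has Euler characteristic $2|V(\Lambda)|-2|E(\Lambda)|$ and as many components as $\Lambda$. Its Euler genus is therefore twice the cycle rank of $\Lambda$.

**Bounding the cycle rank.** Let $B'$ be the subgraph of the modified $H_2$ formed by the seams and by the blue edges that survive in $G_1$. Define $\Lambda'$ like $\Lambda$, but with $B'$ in place of $B$ and with the cycle seams only.

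We claim that $\Lambda'$ is a forest. A cycle seam $C$ separates its sphere of $H_2$. The component of $A$ containing $C$ lies in one closed side, and the component of $B'$ containing $C$ lies in the other. All other components of $A$ and $B'$, and all other seams, are disjoint from $C$. So no other edge of $\Lambda'$ joins nodes on different sides, and $C$ is a cut edge of $\Lambda'$.

Contracting the far components of $B$ does not change its connectivity. The resulting graph is obtained from $B'$ by identifying copies, at most $s$ times. So the subgraph of $\Lambda$ formed by the cycle seams arises from the forest $\Lambda'$ by at most $s$ identifications of nodes. It has cycle rank at most $s$. Adding the path seams, we see that $\Lambda$ has cycle rank at most $s+|\Xi|/2$.

**Completing the embedding.** Delete the chords and suppress the ports. The graph on the glued surface is now a splitting of $G$. Its cost is at most $s+|\Xi|$: there are at most $s$ extra copies within $A$, and at most $|\Xi|$ vertices are represented in both $A$ and $B$. Identifying the copies with tubes gives an embedding of $G$ of Euler genus at most
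$$2\bigl(s+|\Xi|/2\bigr)+2\bigl(s+|\Xi|\bigr)\le604s.$$
All steps can be carried out on signed rotation systems in polynomial time. ∎

*Proof of Theorem 3.* Lemmas 8 and 9 give an embedding of Euler genus $O(\delta K+c'_\delta k)$, where the hidden constant is absolute. Choose $\delta$ to be a sufficiently small multiple of $\min\{\varepsilon,1\}$. ∎

## 5 Splitting Number Has a Constant-Factor Approximation

*Proof of Theorem 1.* Apply Reduction Rule 1 exhaustively. If the graph becomes empty, the input is planar. Otherwise, let $G$ be the reduced graph and $k=\operatorname{sn}(G)$. Start with the planar splitting that gives every edge its own two end vertices. Its cost is at most $2|E(G)|$.

By Theorem 2 and (1), there is an absolute constant $c\ge1$ such that an embedding of Euler genus $g$ yields a planar splitting of cost at most $c(k+g)$. Fix $\varepsilon=1/(2c)$. Given a planar splitting of cost $K$, apply Theorem 3 and then Theorem 2. This yields a planar splitting of cost
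$$K'\le c\,(k+\varepsilon K+c_\varepsilon k)=K/2+c(1+c_\varepsilon)k.$$
Repeat as long as the cost decreases, which happens at most $2|E(G)|$ times. At the end $K\le K'$, so $K\le2c(1+c_\varepsilon)k$. Finally, lift this splitting to the input graph. ∎

Theorem 2 and (1) also describe which graphs have a large splitting number.

**Corollary 1.** *For all graphs $G$, we have $\operatorname{sn}(G)=\Theta(\operatorname{vp}(G)+\operatorname{eg}(G))$.*

Both terms are needed, as toroidal grids and the graphs $K_{3,n}$ show.

**Corollary 2.** *On graphs of maximum degree $\Delta$, the minimum number of vertex deletions and the minimum number of edge deletions needed for planarity can both be approximated within $O(\Delta)$ in polynomial time.*

*Proof.* Let $\operatorname{sk}(G)$ be the optimum for edge deletion. One split can detach an edge from one of its ends, so $\operatorname{sn}(G)\le\operatorname{sk}(G)\le\Delta\operatorname{vp}(G)$. Compute the splitting of Theorem 1, and delete its split vertices or all edges incident with them, respectively. ∎

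## 6 Conclusions

We have shown that the splitting number of an arbitrary graph can be approximated within a constant factor in polynomial time. Both the factor and the degree of the polynomial are very large, the latter because of the exhaustive search in Lemma 6. Finding a practical algorithm with a small factor remains open.

Our proof treats abstract graphs, unit costs, and the plane. It does not cover the EMBEDDED SPLITTING NUMBER problem of [22], in which the unsplit vertices must keep their positions. It would also be interesting to know whether a constant factor is possible when each vertex has its own splitting cost, or when planarity is replaced by another minor-closed class.

## A Additional Material for Section 4

### A.1 Decomposing a Splitting into Pieces

*Proof of Lemma 4.* Let $H$ be the given splitting, which is simple because $G$ is. Let $T_0$ be its set of copies of split vertices, so $|T_0|\le2K$.

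We decompose $H$ recursively. If the current graph has at least four vertices and is not 3-connected, take a separation of minimum order in which each side has a vertex outside the separator. If the separator has two vertices, make them adjacent. Then recurse on both sides.

Both sides are minors of the current graph. For a separator of size two this holds because the graph is then 2-connected, so each side contains a path between the two vertices. In polynomial time we thus obtain a tree decomposition of $H$ with the following properties.

- Adjacent bags share at most two vertices.
- Let $H^+$ be $H$ with all added edges. Each bag induces in $H^+$ a planar graph that is 3-connected or has at most three vertices.
- $H^+$ is planar, since it is built from these graphs by clique-sums of order at most two.
- Each leaf bag has a *private* vertex, meaning one that lies in no other bag.

We claim that each leaf bag has a private vertex in $T_0$. This is clear if the tree has only one node. Otherwise, suppose the claim fails for some leaf, and let $Q$ be a component of the subgraph of $H$ induced by its private vertices. Then $Q$ consists of unsplit vertices and has at most two neighbors in $H$. If there are two, they are adjacent in $H^+$. Since $H^+$ is planar, Reduction Rule 1 applies to $Q$ in $G$. (If the two neighbors are copies of one vertex, contract the edge between them to see this.) This contradicts the assumption that $G$ is reduced.

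For each vertex of $T_0$, mark one node whose bag contains it. This marks at most $2K$ nodes, including all leaves. Also mark all nodes of degree at least three. At most $4K$ nodes are now marked, and the unmarked nodes form paths. Merge each such path into one node whose bag is the union of its bags. The resulting tree has fewer than $8K$ nodes.

Assign each edge of $H$ to one bag that contains both its ends. Each bag with its assigned edges is a piece, and $H_0$ is the disjoint union of the pieces. A vertex of a piece is a terminal if it lies in $T_0$ or in another bag. There are at most $2K+4\cdot8K$ terminals, and they include all copies of vertices that are split in $H_0$.

A piece that comes from an unmarked path has at most four terminals. Indeed, each of its vertices in $T_0$ also lies in a marked bag, so all its terminals lie in one of its two neighboring bags.

A piece with more than four terminals therefore comes from a marked bag, and this bag induces a 3-connected planar graph in $H^+$. Every edge of that graph that is missing from the piece was either added on a separator or assigned to another bag. In both cases its ends are terminals. ∎

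### A.2 Partitioning a Plane Graph of Small Radial Depth

*Proof of Lemma 5.* Let $F$ be a shortest-path forest of the radial graph rooted at $T$. Its root paths have at most $h+1$ nodes. Extend $F$ to a spanning tree by $|T|-1$ *extra* edges. The duals of the radial edges outside this tree form a spanning tree $F^*$ of the medial graph. The nodes of $F^*$ are the edges of $J$, which we identify with the radial faces, and $F^*$ has maximum degree at most four.

Mark the radial faces on both sides of every extra edge, and mark one radial face at each vertex of $T$. This marks at most $3|T|$ nodes of $F^*$. In the minimal subtree of $F^*$ that contains them, also mark all nodes of degree at least three. Now at most $6|T|$ nodes are marked. Deleting them from $F^*$ leaves at most $24|T|$ components, and each component is joined to the marked nodes by at most two edges of $F^*$.

The parts are these components and the single marked nodes. A marked node is an edge of $J$ and so is incident with only two vertices.

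Let $P$ be one of the other parts. Let $\partial P$ be the set of radial edges that have a face of $P$ on exactly one side. This is an even subgraph of the radial graph. It contains no extra edge, because both sides of such an edge are marked. It contains at most two edges outside the spanning tree, namely those dual to the edges of $F^*$ that leave $P$.

Removing these at most two edges from $\partial P$ leaves a subforest of $F$ whose odd-degree nodes are among their at most four ends. Every edge of a forest lies on a path between two nodes of odd degree. Hence all nodes of $\partial P$ lie on the root paths of these ends, and there are at most $4(h+1)$ of them.

Finally, a vertex of $J$ that is incident with both $P$ and another part lies on $\partial P$. This includes every vertex of $T$ incident with $P$, since such a vertex is also incident with a marked face. ∎
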